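\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\sD}{\mathscr D}
\newcommand{\sF}{\mathscr F}
\newcommand{\sS}{\mathscr S}
\newcommand{\oo}{\mathbin{\bar\otimes}}
\newcommand{\FF}{\mathrm{FF}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
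\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Superrigidity of $\Out(F_N)$ for von Neumann equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that for every $N\ge 3$, a countable group which is von Neumann equivalent to $\Out(F_N)$ admits a homomorphism to $\Out(F_N)$ with finite kernel and finite index image. This strengthens the measure equivalence superrigidity theorem of Guirardel and Horbez, and gives a new proof of it. It also implies that the finite index subgroups of $\Out(F_N)$ are $W^*$-superrigid, and that their factors have trivial fundamental group and no subfactors of finite non-integer index.
\end{abstract}

\section{Introduction}

The von Neumann algebra $\L(\Gamma)$ of a countable group \cite{MvN43} and the orbit structure of its measure preserving actions lead to two ways of comparing groups: $W^*$-equivalence, meaning $\L(\Gamma)\cong\L(\Lambda)$, and measure equivalence. For each of them one would like to find the groups whose equivalence class is as small as possible. On the measure theoretic side, Furman \cite{Fu99} described the groups measure equivalent to a higher rank lattice, and Kida \cite{Ki06} proved that non-exceptional mapping class groups are superrigid. Guirardel and Horbez \cite{GH21} then showed that every group measure equivalent to $\Out(F_N)$, $N\ge3$, is virtually isomorphic to it.

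The first $W^*$-superrigid groups were constructed by Ioana, Popa and Vaes \cite{IPV10}, and the first ones with property (T) in \cite{CIOS21}. Connes' rigidity conjecture is now known to fail in general (see \cite{Zh26}), but there has been recent progress for classical groups. A solution for property (T) lattices over local fields of characteristic zero was announced in \cite{OAI26}, and Chifan, Flood and Suzuki \cite{CFS26} proved $W^*$-superrigidity for mapping class groups of closed surfaces of genus at least three. The factors $\L(\Out(F_N))$, $N\ge 3$, were shown to be prime in \cite{Ch26}.

Ishan, Peterson and Ruth \cite{IPR19} placed the two relations in a single framework by allowing the space of a measure equivalence coupling to be noncommutative. The resulting relation, \emph{von Neumann equivalence}, is implied by measure equivalence, by $W^*$-equivalence, and by virtual isomorphism of group factors. Superrigidity for it is correspondingly a stronger property. In this paper we determine the von Neumann equivalence class of $\Out(F_N)$ for all $N\ge3$.

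\subsection{Statements of the main results}

A \emph{fundamental domain} for an action of a group $\Gamma$ on a von Neumann algebra is a projection $e$ with $\sum_{\gamma\in\Gamma}\gamma\cdot e=1$.

\begin{defn}[\cite{IPR19}]
A \emph{coupling} of two countable groups $\Gamma$ and $\Lambda$ is a von Neumann algebra $\M$ with a faithful normal semifinite trace $\Tr$ and a trace preserving action of $\Gamma\times\Lambda$, such that each of $\Gamma$ and $\Lambda$ has a fundamental domain of finite trace. The groups are \emph{von Neumann equivalent} if they have a coupling.
\end{defn}

\begin{main}\label{A}
Let $N\ge3$ and $G=\Out(F_N)$. Let $\Lambda$ be an arbitrary countable group and $\M$ a coupling of $G$ and $\Lambda$.

Then there is a homomorphism $\delta:\Lambda\to G$ with finite kernel and finite index image. Moreover, there are projections $E(x)\in\M$, $x\in G$, with sum $1$ such that $(g,\lambda)\cdot E(x)=E(gx\delta(\lambda)^{-1})$ for all $g,x\in G$ and $\lambda\in\Lambda$.
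\end{main}

Conversely, any group with such a homomorphism is von Neumann equivalent to $G$. The assumption $N\ge3$ is necessary, because $\Out(F_2)$ is virtually free and thus measure equivalent to surface groups. For abelian $\M$, Theorem \ref{A} recovers the main theorem of \cite{GH21}, which is not used in our proof. We deduce Theorem \ref{A} from the following description of self-couplings.

\begin{main}\label{B}
Let $N\ge3$ and $G=\Out(F_N)$. Every coupling $\M$ of $G$ with itself contains a unique family of projections $(E(x))_{x\in G}$ with sum $1$ such that $(g,h)\cdot E(x)=E(gxh^{-1})$ for all $g,h,x\in G$.
\end{main}

Applying Theorem \ref{A} to couplings built from bimodules gives the next statement. As usual, $u_\gamma$ and $v_\lambda$ are the canonical unitaries.

\begin{mcor}\label{C}
Let $N\ge3$ and let $\Gamma<\Out(F_N)$ have finite index.
\begin{enumerate}
\item Let $\Lambda$ be a countable group, $t>0$, and $\theta:\L(\Gamma)^t\to\L(\Lambda)$ a $*$-isomorphism. Then $t=1$, and $\theta(u_\gamma)=\eta(\gamma)wv_{\rho(\gamma)}w^*$ for a character $\eta$, an isomorphism $\rho:\Gamma\to\Lambda$ and a unitary $w$.
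\item Every finite index subfactor of $\L(\Gamma)$ has integer index.
\end{enumerate}
\end{mcor}

We now describe the proof and its sources. Horbez and Wade \cite{HW19} showed that a direct product of nonabelian free groups in $\Out(F_N)$ has at most $2N-4$ factors, and used this to recognize stabilizers of free splittings. Bridson and Wade \cite{BW22} classified the products with $2N-4$ factors. In Section \ref{S5} we obtain analogues of these results inside a coupling. The group theoretic induction intersects each factor with the kernel of a homomorphism, an operation which has no counterpart for von Neumann subalgebras. We replace it by a solidity theorem for an arbitrary group with a finitely generated free normal subgroup (Theorem \ref{solid}). Its proof combines an index count in the style of Gaboriau and Levitt \cite{GL95} with the boundary argument of Section \ref{S3}.

In Section \ref{S6} we associate with a self-coupling a matrix of projections indexed by nonseparating free splittings. This is a noncommutative form of the strategy of \cite{Ki06,GH21}. A matrix of this kind, indexed by curves, appears in \cite{CFS26} for the comultiplication associated with a $W^*$-equivalence. The entries are not known to commute at the outset. In Section \ref{S7} we show that they come from a single partition of unity indexed by $G$, and then extend Furman's argument \cite{Fu99} to noncommutative couplings.

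\section{Preliminaries}

\subsection{Terminology}

Groups are countable, cyclic groups may be trivial, and $H_x$ denotes the stabilizer of $x$ in $H$. Von Neumann algebras are assumed to have separable predual. This is harmless, since a coupling can be replaced by the subalgebra generated by the translates of its two fundamental domains.

Suppose that $H$ acts on $(\N,\Tr)$, preserving the trace, with a fundamental domain $e$. Then $\Tr_H(x)=\Tr(exe)$ is a faithful normal semifinite trace on the fixed point algebra $\N^H$, independent of $e$ \cite{IPR19}. Every subgroup $L<H$ has a fundamental domain which is a sum of translates of $e$, and so
\begin{equation}\label{trace}
\Tr_L(x)=\Tr_H\Big(\sum_{h\in H/L}h\cdot x\Big)\quad\text{for all positive }x\in\N^L.
\end{equation}

\begin{defn}
A \emph{$(\Sigma,H)$-system} consists of a semifinite algebra $(\N,\Tr)$, commuting unitary representations $\pi$ of $\Sigma$ and $r$ of $H$ in $\N$ such that $\ad r$ has a fundamental domain, and a nonzero $(\Sigma,H)$-finite projection $q$. Here, for $K<\Sigma$ and $L<H$, a projection $c$ is \emph{$(K,L)$-finite} if it commutes with $\pi(K)$ and $r(L)$, and $\Tr_L(c)<\infty$.
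\end{defn}

The matrix units $r(g)er(h)^*$ identify $\N$ with $\Q\oo\mathbb B(\ell^2H)$, where $\Q=e\N e$ and $r$ is the right regular representation. Thus $\pi$ takes values in
\[\B:=\N^H=\Q\oo\L(H).\]
We represent $\N$ on $L^2(\B)=L^2(\Q)\otimes\ell^2H$. Then $\N^L$ is the commutant of the right action of $\Q\oo\L(L)$, that is, the basic construction. For $D\subset H$ we write $1_D$ for the projection onto $L^2(\Q)\otimes\ell^2D$.

\subsection{Popa's intertwining techniques}

Fix a $(\Sigma,H)$-system. For $K<\Sigma$ and $L<H$ let
\[p(K,L)=\bigvee\{c\le q: c\text{ is a }(K,L)\text{-finite projection}\}.\]
This projection is nonzero exactly when $\pi(K)''q$ intertwines into $\Q\oo\L(L)$ in the sense of \cite{Po03}. It is central in $q\N^{K\times L}q$ and depends equivariantly on $(K,L)$. Such projections were used in \cite{HPV10,CFS26}. We prove the properties that we need.

Let $\sD$ be a family of subsets of $H$. A set of vectors in $L^2(\B)$ is \emph{$\sD$-tight} if for each $\varepsilon>0$ there is $D\in\sD$ with $\|\xi-1_D\xi\|<\varepsilon$ for all its elements $\xi$. We say \emph{$L$-tight} when $\sD$ consists of the subsets of finite unions of cosets $gL$. For each $K<\Sigma$ fix a symmetric probability measure $\mu$ with support $K$, and put $\mu^K_n=\frac1n\sum_{m=1}^n\mu^{*m}$.

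\begin{lem}\label{loc}
Let $K<\Sigma$, $L,L'<H$ and $\xi\in qL^2(\B)$.
\begin{enumerate}
\item If $p(K,L)\xi=0$, then $\int\|1_{gL}\pi(s)\xi\|^2\,d\mu^K_n(s)\to0$ for every $g\in H$.
\item We have $p(K,L)\xi=\xi$ if and only if $\pi(K)\xi$ is $L$-tight. In particular, $p(K,L)$ is decreasing in $K$, increasing in $L$, and unchanged when $L$ is replaced by a finite index subgroup.
\item $p(K,L)p(K,L')=p(K,L\cap L')$.
\item Let $(c_x)$ be an $H$-equivariant family of pairwise orthogonal $K$-invariant subprojections of $q$, indexed by an $H$-set. Then $c_x$ is $(K,H_x)$-finite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The element $y=q1_{gL}q\in\N^L$ satisfies $\Tr_L(y)=\Tr_H(q)<\infty$. By the mean ergodic theorem in $L^2(\N^L)$, the averages $\int\pi(s)^*y\pi(s)\,d\mu_n^K(s)$ converge in $L^2$, hence strongly, to a $K$-invariant element of finite trace. Its support lies under $p(K,L)$.

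(2) Let $c$ be $(K,L)$-finite and $c\xi=\xi$. As $D$ increases through finite unions of cosets, $y_D=c(1-1_D)c$ satisfies $\Tr_L(y_D)\to0$. A normal functional on $c\N^Lc$ is $\|\cdot\|_1$-continuous on the unit ball. So $\langle\pi(s)^*y_D\pi(s)\xi,\xi\rangle\to0$ uniformly in $s\in K$, which is tightness. The vectors with tight orbit form a closed subspace. By (1), it contains no nonzero vector annihilated by $p(K,L)$.

(3) Let $\xi$ be in the range of $p(K,L)-p(K,L\cap L')$ and $\eta$ in that of $p(K,L')$. By (2), $\langle\xi,\eta\rangle$ is approximated, uniformly in $s\in K$, by $\langle1_{D\cap D'}\pi(s)\xi,\pi(s)\eta\rangle$, where $D\cap D'$ is a finite union of cosets of $L\cap L'$. Averaging and using (1) gives $\langle\xi,\eta\rangle=0$.

(4) This follows from \eqref{trace}.
\end{proof}

\begin{lem}\label{prod}
Suppose that $\sD$ contains the finite sets and is closed under finite unions and products. Assume that $q$ is the supremum of the $p(K,L)$ over subgroups $L\in\sD$. If $x\in q\B q$ and $\Omega\subset\Sigma$ are such that $\pi(\Omega)x$ is $\sD$-tight, then $\pi(K\Omega)x$ is $\sD$-tight.
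\end{lem}

\begin{proof}
Fix $\varepsilon>0$. By Lemma \ref{loc}(2), there is a finite union $D$ of cosets of subgroups in $\sD$ such that $y_s=1_D(\pi(s)q)$ satisfies $\|\pi(s)q-y_s\|_2<\varepsilon$ for all $s\in K$. Restricting a Fourier series to one coset is contractive in operator norm. By inclusion--exclusion, $\|y_s\|\le C$ for some $C$ depending only on $D$. Choose $D'\in\sD$ with $\|(1-1_{D'})\pi(t)x\|_2<\varepsilon/C$ for $t\in\Omega$. Then $\pi(st)x$ is within $\varepsilon(\|x\|+1)$ of $y_s\,1_{D'}(\pi(t)x)$, which is supported on $DD'$.
\end{proof}

\subsection{Relative amenability}

Consider the $K$-invariant positive functionals on $q\N^Lq$ whose restriction to $q\B q$ is normal, and let $a(K,L)\in q\B q$ be the supremum of the supports of these restrictions. This is the largest projection on which $\pi(K)''$ is amenable relative to $\Q\oo\L(L)$ \cite[Theorem 2.1]{OP07}. We use the following facts.
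\begin{enumerate}
\item[(A1)] $a(K,L)$ is central in $\pi(K)'\cap q\B q$ and invariant under the normalizer of $K$ in $\Sigma$.
\item[(A2)] If $F\lhd H$, then $a(K,F)a(K,L)=a(K,F\cap L)$.
\item[(A3)] $p(K,L)\le a(K,L)$. If $L$ is amenable, then $a(K,L)=a(K,1)$.
\end{enumerate}
Fact (A1) and the inequality in (A3) follow from the definition. Fact (A2) is \cite[Proposition 2.7]{PV11}, and the rest of (A3) is \cite[Proposition 2.4]{OP07}. These references assume that the trace of $\Q$ is finite. Our case reduces to theirs by amplification and by cutting with central projections, since $\Tr_H(q)<\infty$.

We call $K$ \emph{nondegenerate} if $a(K,1)=0$. Two operations on systems will be used repeatedly.

\emph{Restriction.} A nonzero $(\Sigma_0,H_0)$-finite projection $q_0\le q$ defines a $(\Sigma_0,H_0)$-system on the same algebra. The projections $p(K,L)$ get multiplied by $q_0$, and nondegenerate subgroups of $\Sigma_0$ stay nondegenerate. When $H_0=H$ we speak of \emph{cutting}, and then the $a(K,L)$ also get multiplied by $q_0$.

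\emph{Quotient.} If $F\lhd H$, then $H/F$ acts on $(\N^F,\Tr_F)$ with a fundamental domain. The algebra $\N^F\rtimes(H/F)$, with the same $\pi$ and $q$, is a $(\Sigma,H/F)$-system. For $F<L<H$, its projections $p(K,L/F)$ and $a(K,L/F)$ equal $p(K,L)$ and $a(K,L)$. Indeed, its $L/F$-fixed algebra contains $\N^L$, and the canonical expectation maps it onto $\N^L$, preserving the traces and commuting with $\Sigma$. This is a form of \cite[Proposition 3.4]{CIK13} and \cite[Proposition 2.12]{CDD23}.

\subsection{Free splittings and twist groups}\label{twists}

From now on $N\ge3$ and $G=\Out(F_N)$. A \emph{free splitting} is a minimal action on a simplicial tree with trivial edge stabilizers. Let $\sS$ be the set of one-edge nonseparating free splittings of $F_N$. They correspond to the conjugacy classes of free factors of rank $N-1$. Two splittings are \emph{compatible} if they have a common refinement. Distinct, pairwise compatible elements of $\sS$ are the edges of a single free splitting \cite{SS00}.

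For a finitely generated nonabelian free group $A$ and $j\ge1$, set
\[M_j(A)=\{(\alpha_1,\dots,\alpha_j)\in\Aut(A)^j:\text{the }\alpha_i\text{ have the same outer class}\},\]
and let $M_0(A)=\Out(A)$. The inner automorphisms in the $i$-th coordinate form a normal subgroup $A^{(i)}\cong A$. Its centralizer is $\ker\alpha_i$, and the quotient by it is $M_{j-1}(A)$.

If $F_N=A*\langle t_1,\dots,t_m\rangle$, we embed $M_{2m}(A)$ in $G$. The tuple $(\ad(v_i)\circ\varphi)_i$ is sent to the class of the automorphism which equals $\varphi$ on $A$ and maps $t_l$ to $v_{2l-1}^{-1}t_lv_{2l}$. For $m=1$ the image is an index two subgroup $G_S^0$ of the stabilizer of the corresponding $S\in\sS$. We then call $A^{(1)}$ and $A^{(2)}$ the \emph{twist groups} of $S$. If $B$ is one of them, $\bar B$ denotes the other. A \emph{small twist group} is a rank two free factor of a twist group. All small twist groups are conjugate in $G$.

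Fix a basis $a,b,t_1,\dots,t_{N-2}$ of $F_N$ and put
\[V=\langle a,b\rangle,\quad k=2N-4,\quad R=M_k(V)<G,\quad V_i=V^{(i)},\quad P=V_1\times\dots\times V_k.\]
Each $V_i$ is a small twist group. We call the indices $2l-1$ and $2l$ \emph{partners}. If $i\neq j$ are not partners, then $\{v^{(i)}v^{(j)}:v\in V\}$ is again a small twist group. For instance, the automorphisms $t_1\mapsto t_1v$, $t_2\mapsto t_2v$ move only $t_1$ in the basis where $t_2$ is replaced by $t_2t_1^{-1}$. Let $\tilde R$ be the group of elements of $G$ which permute $V_1,\dots,V_k$ by conjugation.

\begin{lem}\label{tw}
Let $F_N=A*\langle t\rangle$ and let $S\in\sS$ be the corresponding splitting.
\begin{enumerate}
\item If $w\in F_N$ is not conjugate into $A$, the stabilizer of its conjugacy class in either twist group of $S$ is cyclic.
\item If a nonabelian subgroup of a twist group of $T\in\sS$ fixes the conjugacy class of each element of $A$, then $T=S$. Distinct twist groups have cyclic intersection, and so do distinct small twist groups.
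\item $R$ is the kernel of the action of $\tilde R$ on $\{V_1,\dots,V_k\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the twists $t\mapsto tu$. After inverting and conjugating, write $w=ta_1t^{\epsilon_2}a_2\cdots t^{\epsilon_m}a_m$ in cyclically reduced form, with indices modulo $m$. The image of $w$ is cyclically reduced, and $a_1$ is replaced by $ua_1$ if $\epsilon_2=1$, or by $ua_1u^{-1}$ if $\epsilon_2=-1$. In the latter case $a_1\ne1$. If the class of $w$ is fixed, the new syllable belongs to $\{a_1,\dots,a_m\}$. So the stabilizer is a virtually cyclic free group.

(2) By (1), every element of $A$ is elliptic in $T$. So $A$ is elliptic and $T=S$. As the two twist groups of $S$ intersect trivially, the second assertion follows for twist groups. For small ones, recall that the intersection of two free factors is a free factor of each.

(3) Let $g$ normalize every $V_i$, and let $A_l$ be generated by the basis elements other than $t_l$. By (2), $g$ fixes the conjugacy class of each $A_l$ and preserves both of its twist groups. Since $g$ normalizes $V_1$, it has a representative $\Phi$ with $\Phi(V)=V$. By malnormality $\Phi(A_l)=A_l$ for all $l$, so $\Phi$ preserves each $V*\langle t_l\rangle$. Hence $\Phi(t_l)\in Vt_lV$.
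\end{proof}

The next lemma is close to the results on twists in \cite{HW19}.

\begin{lem}\label{comp}
\begin{enumerate}
\item Distinct $S,T\in\sS$ are compatible if and only if both twist groups of $S$ intersect $G_T$ nontrivially.
\item Let $S_1,S_2\in\sS$ be the edges of a two-petal rose $F_N=C*\langle t_1,t_2\rangle$. Then $S_1$ and $S_2$ are the only elements of $\sS$ with finite orbit under $G_{S_1}\cap G_{S_2}$. In particular, $\{S\}$ is the only finite $G_S$-orbit in $\sS$.
\end{enumerate}
\end{lem}

\begin{proof}
If an automorphism $\varphi$ fixes a splitting $T$, there is an isometry $I_\varphi$ of the tree $T$ with $I_\varphi(gy)=\varphi(g)I_\varphi(y)$.

(1) A splitting with two nonseparating edges has nontrivial vertex groups, since $N\ge3$. So if $S$ and $T$ are compatible, there are nontrivial twists at both ends of $S$ which preserve their common refinement.

Conversely, let $S$ correspond to $A*\langle t\rangle$, and suppose that $\varphi:t\mapsto tu$ and $\psi:t\mapsto u't$ fix $T$, where $u,u'\in A\setminus\{1\}$. As $T\ne S$, the group $A$ has a nontrivial minimal subtree $Y\subset T$, and $Y$ is not a line. The isometries $I_\varphi,I_\psi$ commute with $A$, so they are the identity on $Y$. If $g\notin A$, then one of $\varphi,\psi$ changes the last $A$-syllable of the reduced form of $g$. Hence
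\begin{equation}\label{last}
\varphi(g)=g\ \text{ and }\ \psi(g)\in Ag\quad\Longrightarrow\quad g\in A.
\end{equation}
If $gY$ and $Y$ share an edge, then $\varphi(g)=g=\psi(g)$, so $g\in A$. Thus the trees $gY$, $g\in F_N/A$, partition the edges of $T$.

Both $I_\varphi$ and $u'^{-1}I_\psi$ preserve $Y$ and $tY$. If these two trees were disjoint, both isometries would fix an edge between them, say in $gY$. Then $\varphi(g)=g$ and $\psi(g)=u'g$. By \eqref{last} we would get $g\in A$ and $u'=1$. So $Y\cap tY$ is a single vertex. Blow up each vertex $gA$ of the tree $S$ into $gY$, attaching each edge of $S$ at the vertex where the two corresponding trees meet. Collapsing the edges of $S$ gives a tree which maps to $T$ bijectively on edges. We have therefore constructed a common refinement.

(2) Let $T$ have finite orbit. There is $n\ge1$ such that all the twists $x\mapsto c^nx$, with $c\in C$ and $x\in\{t_1^{\pm1},t_2^{\pm1}\}$, fix $T$. So the translation length of $c^{nm}t_1$ in $T$ does not depend on $m$. If $c$ were hyperbolic, the axes of $c$ and $t_1ct_1^{-1}$ would have bounded overlap, and this length would tend to infinity. Hence $C$ fixes a vertex $v$, which is unique and so is fixed by the isometries of all these twists.

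If $t_1$ or $t_2$ fixes $v$, then $T\in\{S_1,S_2\}$. Suppose otherwise. Let $x\neq y$ in $\{t_1^{\pm1},t_2^{\pm1}\}$ and $c_0,c\in C$ with $c\ne1$. The isometry of $y\mapsto c^ny$ fixes $[v,xv]$ and maps $[v,c_0yv]$ to $[v,c_0c^nyv]$. Since edge stabilizers are trivial, $[v,xv]$ and $[v,c_0yv]$ have different first edges. Thus the equivariant map from the tree of the rose to $T$, sending the base vertex to $v$, is locally injective. So $v$ has stabilizer $C$, which is impossible as $C$ has rank $N-2$. The last assertion follows by varying $S_2$.
\end{proof}

\subsection{Free factor graphs}

Let $\sF=\{[A_1],\dots,[A_m]\}$ be a proper free factor system of $F_n$, possibly empty, where $n\ge3$. Let $\Out(F_n,\sF)$ be the group fixing each $[A_i]$, and let $\Out(F_n,\sF^{(t)})$ be the kernel of its map to $\prod_i\Out(A_i)$. The system is \emph{sporadic} if $m=1$ and $F_n=A_1*\mathbb Z$, or if $m=2$ and $F_n=A_1*A_2$. In the second case $\Out(F_n,\sF)\cong\Aut(A_1)\times\Aut(A_2)$.

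A \emph{proper relative free factor} is a vertex group of a nontrivial free splitting in which the $A_i$ are elliptic, provided it is nontrivial and not conjugate to any $A_i$. The stabilizer of its conjugacy class in $\Out(F_n,\sF)$ lies in $\Out(F_n,\sF')$ for a strictly larger proper system $\sF'$.

An action of a group $F$ on a Borel space $Y$ is \emph{Borel amenable} if there are Borel maps $m_l:Y\to\mathrm{Prob}(F)$ with $\|m_l(gy)-gm_l(y)\|_1\to0$ for all $g\in F$ and $y\in Y$. The following results are our main external input.

\begin{thm}\label{geom}
Let $\sF$ be nonsporadic. The group $\Out(F_n,\sF)$ acts on the compact metrizable closure $\mathbb P\overline{\mathcal O}$ of relative outer space, and isometrically on a hyperbolic graph $\FF$, the relative free factor graph. The stabilizer of a proper relative free factor has bounded orbits in $\FF$. There is an invariant Borel set $\mathbb P\mathcal{AT}\subset\mathbb P\overline{\mathcal O}$, of arational trees, with the following properties.
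\begin{enumerate}
\item \emph{\cite[Theorem 3]{GH19}} If a sequence in outer space converges to a point of $\mathbb P\mathcal{AT}$, its image under the natural equivariant map to $\FF$ converges to a point of $\partial\FF$.
\item \emph{\cite{Re12,Ho14}, see also \cite{BGH17,GH19}.} There is an equivariant Borel map from $\mathbb P\overline{\mathcal O}\setminus\mathbb P\mathcal{AT}$ to the nonempty finite sets of conjugacy classes of proper relative free factors.
\item \emph{\cite[Theorem 6.4]{BGH17}, \cite[Proposition 7.2]{GHL20}} The action of $\Out(F_n,\sF^{(t)})$ on $\partial\FF$ is Borel amenable.
\end{enumerate}
\end{thm}

\section{Boundary measures for commuting subgroups}\label{S3}

In this section we attach a measure on the Stone--\v Cech compactification $\beta H$ to a subgroup of $\Sigma$, and use it to control the centralizer of that subgroup. The method belongs to the line of \cite{Oz03,BC14,BIP18}. We need to allow Borel boundary maps and an arbitrary coefficient algebra $\Q$.

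Fix a $(\Sigma,H)$-system with $\Tr_H(q)=1$, and a subgroup $K<\Sigma$. Let $\Phi$ be a weak$^*$ cluster point of the states
\[T\mapsto\int\langle T\pi(s)q,\pi(s)q\rangle\,d\mu_n^K(s)\]
on $\mathbb B(L^2(\B))$, and let $(\rho,\cH,\xi)$ be its GNS representation. Through $\rho$, the algebra $\B$ acts on $\cH$ on the left and on the right, and $\langle x\xi,\xi\rangle=\langle\xi x,\xi\rangle=\Tr_H(xq)$.

The restriction of $\rho$ to $\ell^\infty(H)=C(\beta H)$ has a regular spectral measure $\mathsf E$. It commutes with both actions of $\Q$ and is covariant for both actions of $H$. Put $\nu_K=\langle\mathsf E(\cdot)\xi,\xi\rangle$. We write $\B_0$ for the algebraic tensor product $\Q\otimes\mathbb C[H]$.

The first lemma adapts the stationary measure argument of \cite{Ho14,GH19}.

\begin{lem}\label{stat}
Let $Z\subset\beta H$ be a left invariant Borel set and $c:Z\to X$ an equivariant Borel map to a countable $H$-set. If $p(K,H_x)=0$ for every $x\in X$, then $\nu_K(Z)=0$.
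\end{lem}

\begin{proof}
Write $\mathsf E_x=\mathsf E(c^{-1}(x))$. Fix $x$ and let $\mathbb E$ be the expectation of $\B$ onto $\Q\oo\L(H_x)$. For $y\in\B_0$, covariance gives
\[\mathsf E_xy\Big(1-\sum_{x'\in Hx}\mathsf E_{x'}\Big)=0,\qquad \mathsf E_xy\mathsf E_{gx}=\mathsf E_x\mathbb E(yu_g)u_g^*.\]
Given $\varepsilon>0$, choose a finite set $I\subset H$ such that $\|\sum_{x'\in Hx\setminus Ix}\mathsf E_{x'}\xi\|<\varepsilon$. Then
\[\|\mathsf E_xy\xi\|\le\varepsilon+\sum_{g\in I}\|\mathbb E(yu_g)u_g^*q\|_2\]
for all contractions $y\in\B_0$, and hence for all contractions in $\B$ by Kaplansky's theorem. Taking $y=\pi(s)q$ gives
\[\|\mathsf E_x\pi(s)\xi\|\le\varepsilon+\sum_{g\in I}\|1_{H_x}\pi(s)(qu_g)\|_2.\]
For each $n$ we have $\Phi(T)=\int\Phi(\pi(s)^*T\pi(s))\,d\mu_n^K(s)$. This identity between vector functionals extends to the weak closure of the image of $\rho$, which contains $\mathsf E_x$. So $\|\mathsf E_x\xi\|^2=\int\|\mathsf E_x\pi(s)\xi\|^2\,d\mu_n^K(s)$. Letting $n\to\infty$ and using Lemma \ref{loc}(1), we get $\|\mathsf E_x\xi\|\le\varepsilon$.
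\end{proof}

\begin{thm}\label{bdry}
Let $F\lhd H$ and let $Y$ be a Borel $H$-space on which $F$ acts Borel amenably. Let $Z\subset\beta H$ be a Borel set invariant under left and right translations, and $b:Z\to Y$ a Borel map with $b(g\omega h)=gb(\omega)$ for all $g,h\in H$. Assume that $\nu_K(Z)=1$.

Then every nondegenerate subgroup $K'<\Sigma$ commuting with $K$ satisfies $a(K',F)=0$.
\end{thm}

\begin{proof}
The closed span $\cH_0$ of $\B\xi\B$ is a normal $\B$-bimodule. Let $e_0$ be the projection onto it. For a bounded Borel function $f$ on $Y$, put $\mathsf E_f=\int_Zf\circ b\,d\mathsf E$. This operator commutes with the left action of $\Q$ and the right action of $\B_0$. Let $\cH_1$ be the closed span of the spaces $\mathsf E_f\cH_0$. It is invariant under the $\mathsf E_f$ and both actions of $\B_0$. Since $\nu_K(Z)=1$, we have $\cH_0\subset\cH_1\subset\mathsf E(Z)\cH$.

The right action of $\B$ given by $\rho$ need not be normal outside $\cH_0$, so we first replace it. The $\Q$-$\B_0$-bimodule $\cH_1$ is spanned by the ranges of bimodular operators defined on $\cH_0$. By polar decomposition, there is a $\Q$-$\B_0$-bimodular isometry $U$ from $\cH_1$ into a multiple of $\cH_0$. Let $J$ be the canonical conjugation on $L^2(\B)$, so that $J\N J$ is the commutant of the left action of $\Q$. Define
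\[\Psi_0:J\N J\to\mathbb B(\cH_1),\qquad\Psi_0(T)=U^*(e_0\rho(T)e_0\otimes1)U.\]
This map is unital and completely positive, and its values commute with the left action of $\Q$. The range of $U$ is invariant under the right action of $\B_0$, hence of $\B$. So $\Psi_0$ restricts to a normal representation of $J\B J$ extending the right action of $\B_0$, and $\Psi_0$ is bimodular for this representation. We use it as the right action of $\B$ on $\cH_1$. It agrees with the original one on $\cH_0$, and it commutes with the $\mathsf E_f$ and with the left action of $\B_0$.

Next we average over $F$. Take $m_l:Y\to\mathrm{Prob}(F)$ as in the definition of Borel amenability, and set $\eta_l(y)=m_l(y)^{1/2}\in\ell^2F$. Define isometries
\[W_l:\cH_1\to\ell^2F\otimes\cH_1,\qquad W_l\zeta=\sum_{h\in F}\delta_h\otimes u_h^*\mathsf E_{\eta_l(\cdot)(h)}\zeta.\]
They intertwine the left actions of $\Q$ and the right actions of $\B$. For $g\in F$, dominated convergence gives
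\[\|W_lu_g\zeta-(\lambda_g\otimes1)W_l\zeta\|^2=\int_Z\|\eta_l(gb(\omega))-g\eta_l(b(\omega))\|^2\,d\langle\mathsf E(\omega)\zeta,\zeta\rangle\to0.\]
Let $\Psi:J\N J\to\mathbb B(\cH_0)$ be a pointwise weak cluster point of the maps $T\mapsto e_0W_l^*(1\otimes\Psi_0(T))W_le_0$. It is unital, completely positive and $J\B J$-bimodular. Its values commute with the left actions of $\Q$ and $F$. Since $\cH_0$ is normal, they commute with the left action of $\Q\oo\L(F)$.

Finally, the map $C:L^2(\B)\to\cH_0$, $Cx=x\xi$, is left $\B$-modular and $C^*C=JqJ$. It also intertwines the right actions of $\pi(K')$, because $\pi(s)\xi=\xi\pi(s)$ for $s\in K'$. Therefore
\[\Theta(T)=JC^*\Psi(JTJ)CJ\]
defines a $K'$-equivariant, unital, completely positive map $q\N q\to q\N^Fq$, which sends $q\B q$ normally into itself. If $a(K',F)\ne0$, composing $\Theta$ with a functional witnessing this gives $a(K',1)\ne0$.
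\end{proof}

\section{Solidity results for groups with a free normal subgroup}\label{S4}

We first construct a boundary map to which Theorem \ref{bdry} applies. The proof adapts the index count of \cite{GL95} to an ultrapower of a Cayley tree.

\begin{lem}\label{index}
Let $F$ be a free group of rank $n\ge2$. Let $\omega$ be an ultrafilter on $\Aut(F)$ such that $\lim_{\varphi\to\omega}\varphi(w)$, taken in $F\cup\partial F$, lies in $\partial F$ for every $w\ne1$. Then these limits form a set of at most $2n$ points.
\end{lem}

\begin{proof}
Let $T$ be the Cayley tree for a basis $I$, with base vertex $o$. The group $F$ acts freely on the graph $T^\omega$ by $w\cdot(y_\varphi)=(\varphi(w)y_\varphi)$. By assumption, distinct vertices of $T\subset T^\omega$ lie in distinct orbits.

Suppose that $w_1,\dots,w_m$ have distinct limits, and let $l=\max_i|w_i|$. Let $X_\varphi\subset T$ be the convex hull of $\{\varphi(w)o:|w|\le l\}$, and let $X\subset T^\omega$ be the ultraproduct of these finite trees. For $s\in I$ put $X_s=X\cap s\cdot X$, an ultraproduct of nonempty subtrees of the $X_\varphi$. A finite tree satisfies $\sum_y(\deg y-2)=-2$. In our trees the number of nonzero terms is bounded independently of $\varphi$, so the identity holds for $X$ and for each $X_s$.

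Form a graph on the vertices of $X$ by joining $y$ to $s^{-1}\cdot y$ whenever $s\in I$ and $y\in X_s$. It is a forest, because the action is free. For a component $C$ define
\[i(C)=\sum_{y\in C}(\deg_Xy-2)-\sum_{s\in I}\sum_{y\in C\cap X_s}(\deg_{X_s}y-2).\]
Then $\sum_Ci(C)=2n-2$. We claim that
\begin{equation}\label{ind}
i(C)\ge\deg_Xy-2\quad\text{for every }y\in C.
\end{equation}
Take a finite subtree $C_0\subset C$ containing $y$ and all the vertices and edges that contribute to $i(C)$. Let $C_0'$ be the graph whose vertices are the pairs $(z,\epsilon)$, with $z\in C_0$ and $\epsilon$ an edge of $X$ at $z$. Over the edge of $C_0$ from $z$ to $s^{-1}\cdot z$, join $(z,\epsilon)$ to $s^{-1}\cdot(z,\epsilon)$ whenever $\epsilon\subset X_s$. Then $i(C)=\chi(C_0')-2$. The projection $C_0'\to C_0$ is locally injective, so each component of $C_0'$ is a tree which embeds in $C_0$. There are thus at least $\deg_Xy$ components, which proves \eqref{ind}.

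The vertices of degree one in $X$ are among the $w\cdot o$ with $|w|\le l$, and these all lie in the component of $o$. So $i(C)\ge0$ for every other component. Now $X$ contains the union $X'\subset T$ of the rays from $o$ to the $m$ limit points, and the vertices of $X'$ lie in distinct components. By \eqref{ind},
\[m-2=\sum_{y\in X'}(\deg_{X'}y-2)\le2n-2.\qedhere\]
\end{proof}

For the rest of the section, fix a $(\Sigma,H)$-system, a finitely generated nonabelian free subgroup $F\lhd H$, and commuting subgroups $K,K'<\Sigma$.

\begin{thm}\label{solid}
Assume that $K$ is nondegenerate and $a(K,F)=q$. Then $p(K',C_H(W))\ne0$ for some nonabelian subgroup $W<F$.
\end{thm}

\begin{proof}
Suppose first that $p(K',C_H(w))=0$ for every $w\in F\setminus\{1\}$. Let $Z$ be the set of $\omega\in\beta H$ such that $\lim_{h\to\omega}hwh^{-1}\in\partial F$ for all such $w$. The complement of $Z$ is the union of the closures of the sets $\{h:hwh^{-1}=w'\}$, and each of these sets is empty or a coset of $C_H(w)$. By Lemma \ref{loc}(1), $\nu_{K'}(Z)=1$. By Lemma \ref{index},
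\[b(\omega)=\Big\{\lim_{h\to\omega}hwh^{-1}:w\in F\setminus\{1\}\Big\}\]
defines a Borel map from $Z$ to the space $Y$ of nonempty finite subsets of $\partial F$. Right translation of $\omega$ only permutes the elements $w$, so $b(g\omega h)=gb(\omega)$. The action of $F$ on $\partial F$ is amenable, and averaging over a finite set shows that its action on $Y$ is Borel amenable. Theorem \ref{bdry}, with the roles of $K$ and $K'$ exchanged, gives $a(K,F)=0$, a contradiction.

Since roots in $F$ are unique, it follows that $p(K',C_H(D))\ne0$ for some maximal cyclic subgroup $D<F$. Suppose that the theorem fails. Two distinct maximal cyclic subgroups generate a nonabelian group, so the projections $p(K',C_H(D))$ are pairwise orthogonal by Lemma \ref{loc}(3). They are $K$-invariant. By Lemma \ref{loc}(4), $p(K,N_H(D))\ne0$ for some $D$. As $N_H(D)\cap F=D$, facts (A2) and (A3) give $a(K,1)=a(K,D)\ne0$, a contradiction.
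\end{proof}

\begin{cor}\label{two}
If $K$ and $K'$ are both nondegenerate, then $a(K,F)a(K',F)=0$.
\end{cor}

\begin{proof}
Otherwise, replace $\Sigma$ by $KK'$ and cut by this product. Take $W$ from Theorem \ref{solid}. Since $C_H(W)\cap F=1$, facts (A2) and (A3) give $a(K',1)\ne0$.
\end{proof}

When the system is finite on both sides, we can take $W=F$.

\begin{prop}\label{full}
Assume that $K$ is nondegenerate, $a(K,F)=q$ and $K'\lhd\Sigma$. Assume also that $\ad\pi$ has a fundamental domain and that $\Tr_\Sigma(q)<\infty$. Then $p(K',C_H(F))=q$.
\end{prop}

\begin{proof}
The projection $p(K',C_H(F))$ is $\Sigma\times H$-invariant. If it differs from $q$, we may cut and assume that it is zero. The subgroups $C_F(X)$, with $X\subset H$, have rank at most that of $F$ \cite{DV96}. Subgroups of bounded rank in a free group satisfy the ascending chain condition \cite{Ta51}. By Theorem \ref{solid}, there is therefore a nonabelian subgroup $W$ of this form which is maximal subject to $p(K',C_H(W))\ne0$.

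As $W'$ runs over the $H$-conjugates of $W$, the projections $p(K',C_H(W'))$ are pairwise orthogonal, by maximality and Lemma \ref{loc}(3). They lie in $q\N^\Sigma q$ and have the same trace $\Tr_\Sigma$. So $W$ has finitely many conjugates. A nontrivial finitely generated subgroup of $F$ whose normalizer has finite index has finite index itself. By uniqueness of roots, $C_H(W)=C_H(F)$, a contradiction.
\end{proof}

\section{Product rigidity results for $\Out(F_N)$}\label{S5}

\begin{defn}
For a group $H$, let $\rk(H)$ be the supremum of the integers $m$ for which there is a $(K_1\times\dots\times K_m,H)$-system with all $K_j$ nondegenerate.
\end{defn}

The left and right regular representations on $\ell^2H$ show that $\rk(H)\ge m$ if $H$ contains a product of $m$ nonamenable groups. In a system over a product, (A1) shows that the projections $a(K_j,L)$ commute and are invariant under the whole product. We may therefore cut by any Boolean combination of them.

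\begin{lem}\label{rank}
\begin{enumerate}
\item If $L<H$, then $\rk(L)\le\rk(H)$, with equality if the index is finite.
\item $\rk(H_1\times H_2)\le\rk(H_1)+\rk(H_2)$.
\item Let $F\lhd H$. If $F$ is amenable, then $\rk(H)\le\rk(H/F)$. If $F$ is free of finite rank, then $\rk(H)\le\rk(H/F)+1$.
\item $\rk(\Out(F_2))\le1$ and $\rk(\Aut(F_2))\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inclusion $\Q\oo\L(L)\subset\Q\oo\L(H)$ turns a system over $L$ into one over $H$. It extends to an embedding of $\Q\oo\mathbb B(\ell^2L)$ in $\Q\oo\mathbb B(\ell^2H)$, so it preserves nondegeneracy. For finite index, the reverse inequality follows by restriction.

(2) By (A2), after cutting, each factor satisfies $a(K_j,H_1)=0$ or $a(K_j,H_2)=0$. Now pass to the two quotients.

(3) Use (A3), respectively Corollary \ref{two}, and pass to the quotient.

(4) The group $\Out(F_2)$ is virtually free, so (1) and (3) apply. Suppose that $K,K'$ are commuting and nondegenerate in a system over $\Aut(F_2)$. By the first bound, we may cut and assume that $a(K,F_2)=q$. Theorem \ref{solid} gives $p(K',L)\ne0$, where $L$ is the pointwise stabilizer of a nonabelian subgroup $W<F_2$. The group $L$ embeds in $\Out(F_2)=GL_2(\mathbb Z)$. Viewing $F_2$ as the fundamental group of a punctured torus, $W$ contains a nonperipheral element, so $L$ contains no pseudo-Anosov class. Thus $L$ is virtually cyclic, which contradicts (A3).
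\end{proof}

The next result is the analogue of \cite[Theorem 6.1]{HW19}.

\begin{thm}\label{split}
Let $n\ge3$ and $\Sigma=K_1\times\dots\times K_m$. Consider a $(\Sigma,\Out(F_n))$-system in which at least $2n-4$ factors are nondegenerate. Then $p(\Sigma,M_2(A))\ne0$ for some free factor $A<F_n$ of rank $n-1$. Moreover,
\begin{equation}\label{bound}
\rk(M_j(F_n))\le j+2n-4\qquad\text{for all }n\ge2,\ j\ge0,\ (n,j)\ne(2,0).
\end{equation}
\end{thm}

\begin{proof}
For $n=2$, \eqref{bound} follows from Lemma \ref{rank}. Let $n\ge3$ and assume \eqref{bound} in lower ranks. It suffices to prove the first assertion. Indeed, it gives $\rk(\Out(F_n))\le\rk(M_2(F_{n-1}))\le2n-4$, and Lemma \ref{rank}(3) then gives \eqref{bound}.

Let $\sF=\{[A_i]\}$ be a maximal proper free factor system with $p(\Sigma,\Out(F_n,\sF))\ne0$, and restrict to a system over $H=\Out(F_n,\sF)$. If $\sF$ is a single factor of rank $n-1$, we are done. If $F_n=A_1*A_2$, then $\rk(H)\le\rk(\Aut(A_1))+\rk(\Aut(A_2))\le2n-5$, which is impossible.

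Assume that $\sF$ is nonsporadic, and put $F=\Out(F_n,\sF^{(t)})$. Either at least two of the $A_i$ are nonabelian, or all have rank at most $n-2$. In both cases
\begin{equation}\label{small}
\rk(H/F)\le\sum_i\max(0,2\operatorname{rank}A_i-3)\le2n-6.
\end{equation}
Let $X$ be the set of conjugacy classes of proper relative free factors. By maximality, $p(\Sigma,H_x)=0$ for all $x\in X$.

Fix a vertex $o\in\FF$. Let $Z$ be the set of $\omega\in\beta H$ along which $ho$ converges to a point $b(\omega)\in\partial\FF$. In terms of Gromov products, this means that $\sup_v\lim_{h\to\omega}(ho|v)_o=\infty$, where $v$ runs over the vertices. So $Z$ is Borel and $b$ is continuous. Since $d(hh'o,ho)$ does not depend on $h$, we have $b(g\omega h')=gb(\omega)$. Fix also a point $T_0$ of relative outer space. By Theorem \ref{geom}(1), $\lim_{h\to\omega}hT_0$ is not arational when $\omega\notin Z$. Theorem \ref{geom}(2) and Lemma \ref{stat} now show, for any $K<\Sigma$, that
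\begin{equation}\label{escape}
p(K,H_x)=0\text{ for all }x\in X\quad\Longrightarrow\quad\nu_K(Z)=1.
\end{equation}

The projection $q_j=\bigvee_{x\in X}p(K_j,H_x)$ is $\Sigma\times H$-invariant. If $q_j\ne q$, cut by $q-q_j$. By \eqref{escape} and Theorems \ref{geom}(3) and \ref{bdry}, every nondegenerate $K_i$ with $i\ne j$ satisfies $a(K_i,F)=0$. There are at least $2n-5$ of these, contrary to \eqref{small}.

So $q_j=q$ for all $j$. Let $\sD$ be the family of sets $D\subset H$ with $Do$ bounded. Applying Lemma \ref{prod} once for each factor shows that $\pi(\Sigma)q$ is $\sD$-tight. The closure in $\beta H$ of a set in $\sD$ is disjoint from $Z$, so $\nu_\Sigma(Z)=0$. This contradicts \eqref{escape} for $K=\Sigma$.
\end{proof}

Recall that $k=2N-4$ and $R=M_k(V)$. For subgroups of $G$, the following result goes back to \cite{BW22}.

\begin{thm}\label{rose}
Let $\Sigma=K_1\times\dots\times K_k$. In every $(\Sigma,G)$-system with all $K_j$ nondegenerate, $p(\Sigma,R)\ne0$.
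\end{thm}

\begin{proof}
We descend along the chain $G=M_0(F_N)>M_2(F_{N-1})>\dots>M_k(F_2)=R$. So consider a system over $M_j(A)$, where $A=A'*\langle t\rangle$ has rank $n\ge3$ and $k=j+2n-4$. For $0\le i\le j$, let $H_i$ consist of the elements of $M_j(A)$ whose outer class lies in $M_2(A')$ and whose first $i$ coordinates preserve $A'$. The next group in the chain is $H_j=M_{j+2}(A')$. We prove by induction on $i$ that $p(\Sigma,H_i)\ne0$.

Apply Corollary \ref{two} successively to the quotients $M_j(A),\dots,M_1(A)$. After cutting, at least $k-j=2n-4$ factors are nondegenerate in the quotient system over $\Out(A)$. Theorem \ref{split} and a conjugation give $p(\Sigma,H_0)\ne0$.

Now restrict to a system over $H=H_{i-1}$. This group contains $A^{(i)}$, and $\rk(H/A^{(i)})\le k-1$ by \eqref{bound}. After cutting, $a(K_l,A^{(i)})=q$ for some $l$. Let $K'$ be the product of the other $k-1$ factors. For $w\in A$ write $C(w)=\{h\in H:\alpha_i(h)(w)=w\}$. By Theorem \ref{solid}, $p(K',C(w))\ne0$ for some $w\ne1$.

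\begin{claim}\label{hyp}
If $w$ is not conjugate into $A'$, then $p(K',C(w))=0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{hyp}.}
Let $L$ be the stabilizer of the conjugacy class of $w$ in $M_2(A')$. By Lemma \ref{tw}(1), it maps to $M_1(A')$ with cyclic kernel, so $\rk(L)\le2n-5$. The group $C(w)$ maps with cyclic kernel to the preimage of $L$ in $M_{j-1}(A)$. Thus $\rk(C(w))\le j-1+2n-5=k-2$, whereas $K'$ has $k-1$ nondegenerate factors. \hfill$\blacksquare$

\smallskip
For a conjugate $x$ of $A'$ in $A$, put $c_x=\bigvee_{1\ne w\in x}p(K',C(w))$. These projections are $\Sigma$-invariant, and by the claim they are not all zero. If $w\in x$ and $w'\in x'$ are nontrivial and $x\neq x'$, then $ww'$ is not conjugate into $A'$, and $C(w)\cap C(w')<C(ww')$. So the $c_x$ are pairwise orthogonal. They are permuted by $H$ through $\alpha_i$, and the stabilizer of $A'$ is $H_i$. Lemma \ref{loc}(4) gives $p(\Sigma,H_i)\ne0$.
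\end{proof}

\section{Reconstruction of free splittings under von Neumann equivalence}\label{S6}

Let $\M$ be a coupling of $G$ with itself. Then $\N=\M\rtimes(G\times G)$ is a coupling on which both actions are inner. We regard it as a $(G,G)$-system with $q=1$. Exchanging the two actions gives a second system, so each statement below has a \emph{mirror} version. The notation $\Tr_L$ refers to the second action.

The first action has a fundamental domain. Hence every nonamenable $K<G$ is nondegenerate, since a $K$-invariant state on $\N$ would give a $K$-invariant mean on $G$. For the same reason, an infinite $K$ fixes no nonzero projection of finite trace. Therefore
\begin{equation}\label{size}
\text{if }p(K,L)\ne0\text{ and }K\text{ is infinite (resp.\ nonamenable), then so is }L.
\end{equation}
A family $(p_{x,y})$ in $\N$, indexed by pairs from a $G$-set, is \emph{equivariant} if $(g,h)\cdot p_{x,y}=p_{gx,hy}$.

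\begin{lem}\label{match}
Let $X$ be a $G$-set in which $\{x\}$ is the only finite $G_x$-orbit, for every $x$. Let $(p_{x,y})$ and $(p'_{x,y})$ be equivariant families of projections with $\sum_yp_{x,y}=1$ and $\sum_xp'_{x,y}=1$. Then $p_{x,y}=p'_{x,y}$ for all $x,y$.
\end{lem}

\begin{proof}
By Lemma \ref{loc}(4), $x'\mapsto\Tr_{G_y}(p_{x,y}p'_{x',y}p_{x,y})$ is a finite measure on $X$. It is $G_x$-invariant, hence supported at $x$. So $p_{x,y}\le p'_{x,y}$. The reverse inequality is the mirror statement.
\end{proof}

\begin{prop}\label{smalltw}
For every small twist group $K$, the projections $p(K,B)$, where $B$ runs over the twist groups, form a partition of unity. Moreover, $p(V_1,B)=p(V_2,\bar B)$ for every $B$.
\end{prop}

\begin{proof}
Consider any $(K_1\times\dots\times K_k,D)$-system with $D<R$ and all $K_j$ nondegenerate. By \eqref{bound}, $\rk(D/D\cap V_i)<k$, so $\bigvee_ja(K_j,D\cap V_i)=q$ for each $i$. For fixed $j$, these projections are pairwise orthogonal in $i$, by (A2). Hence
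\begin{equation}\label{perm}
q=\sum_{\sigma}q_\sigma,\qquad q_\sigma=\prod_{j=1}^ka(K_j,D\cap V_{\sigma(j)}),
\end{equation}
where $\sigma$ runs over the permutations of $\{1,\dots,k\}$.

\begin{claim}\label{malrose}
If $g\notin\tilde R$, then $\rk(R\cap gRg^{-1})<k$.
\end{claim}

\noindent\emph{Proof of Claim \ref{malrose}.}
Take a system as above with $D=R\cap gRg^{-1}$, and apply \eqref{perm} to both $R$ and $gRg^{-1}$. By (A2), there are permutations $\sigma,\sigma'$ with $a(K_j,V_{\sigma(j)}\cap gV_{\sigma'(j)}g^{-1})\ne0$ for all $j$. These intersections are nonamenable by (A3). Lemma \ref{tw}(2) gives $g\in\tilde R$. \hfill$\blacksquare$

\smallskip
For $x=g\tilde R$ and $y=h\tilde R$, put $c_{x,y}=p(gPg^{-1},hRh^{-1})$. For fixed $x$ these projections are pairwise orthogonal, by the claim. Their sum is $1$, since otherwise Theorem \ref{rose} would apply to its complement. Finite index subgroups of $R$ have rank at least $k$, so the claim also shows that $G/\tilde R$ satisfies the hypothesis of Lemma \ref{match}. Comparing with the mirror family, we get $\sum_xc_{x,y}=1$.

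Thus $c=p(P,R)$ defines an $(R,R)$-system which is finite on both sides. Decompose $c=\sum q_\sigma$ as in \eqref{perm}, with $K_j=V_j$. Each $q_\sigma$ is $R\times R$-invariant. Proposition \ref{full} gives $q_\sigma\le p(\prod_{l\ne j}V_l,\ker\alpha_{\sigma(j)})$ for every $j$. Since $\bigcap_{i\ne j}\ker\alpha_i=V_j$, Lemma \ref{loc}(3) yields
\begin{equation}\label{coord}
q_\sigma\le p(V_j,V_{\sigma(j)})\quad\text{for all }j.
\end{equation}
The translates $(1,h)\cdot q_\sigma$, with $h$ in a transversal for $G/\tilde R$, add up to $1$. So $\bigvee_Bp(V_1,B)=1$. Orthogonality follows from Lemma \ref{tw}(2) and \eqref{size}. This proves the first assertion.

For the second, it suffices to show that $\sigma$ preserves partners whenever $q_\sigma\ne0$. If not, there are $i\ne j$ which are not partners, while $\sigma(i),\sigma(j)$ are. Let $D=\{v^{(i)}v^{(j)}:v\in V\}$, a small twist group, and let $L=V_{\sigma(i)}V_{\sigma(j)}$. By \eqref{coord} and Lemma \ref{prod}, applied in the $(R,R)$-system given by $q_\sigma$, we have $q_\sigma p(D,L)\ne0$. By the first assertion, $q_\sigma p(D,L\cap B)\ne0$ for some twist group $B$. So $L\cap B$ is nonabelian. The group $L$ lies in the product of the two twist groups of one splitting. By Lemma \ref{tw}(2), $B$ is one of these two, and we may assume that $L\cap B=V_{\sigma(j)}$.

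Put $x=q_\sigma p(D,V_{\sigma(j)})$. This is a nonzero element of $\N^R$, and $\pi(D)x$ is $V_{\sigma(j)}$-tight in $L^2(\N^R)$. Since $V_i\subset V_jD$, Lemma \ref{prod} shows that $\pi(V_i)x$ is $V_{\sigma(j)}$-tight. It is also $V_{\sigma(i)}$-tight by \eqref{coord}. Thus $p(V_i,1)\ne0$, contrary to \eqref{size}.
\end{proof}

\begin{thm}\label{matrix}
There is an equivariant family of projections $(p_{S,T})_{S,T\in\sS}$ in $\N$ such that:
\begin{enumerate}
\item $\sum_Tp_{S,T}=1$ for all $S$, and $\sum_Sp_{S,T}=1$ for all $T$;
\item if $p_{S,T}p_{S',T'}\ne0$, then $S,S'$ are compatible if and only if $T,T'$ are;
\item if $S,S'$ are the edges of a two-petal rose, then $p_{S,T}$ and $p_{S',T'}$ commute for all $T,T'$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $A$ be a twist group. We first show that the partition $(p(K,B))_B$ is the same for all small twist groups $K$ which are free factors of $A$. The Nielsen generators of $\Aut(A)$ show that any two of these are joined by a chain in which consecutive terms intersect nontrivially. So let $K,K'$ be two of them with $K\cap K'\ne1$, and suppose that $p(K,B)p(K',B')\ne0$.

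By Proposition \ref{smalltw}, $p(K',B')=p(K'',\bar B')$ for a small twist group $K''<\bar A$. So this projection is $A$-invariant, and Lemma \ref{loc}(4) gives $p(K',B')\le p(K,N_G(B'))$. Lemma \ref{loc}(3) now implies that
\[p(K,B\cap N_G(B'))\ne0\quad\text{and}\quad p(K\cap K',B\cap B')\ne0.\]
By \eqref{size}, $B\cap B'$ is a nontrivial normal subgroup of the nonabelian free group $B\cap N_G(B')$. It is therefore nonabelian, and $B=B'$.

We may thus write $p_{A,B}=p(K,B)$, and we have $p_{\bar A,\bar B}=p_{A,B}$. If $A$ and $B$ are twist groups of $S$ and $T$, put $p_{S,T}=p_{A,B}+p_{A,\bar B}$. This is well defined and equivariant, and $\sum_Tp_{S,T}=1$. By Lemmas \ref{comp}(2) and \ref{match}, the family coincides with its mirror version. This proves (1).

In particular, a nonzero $p_{A,B}$ defines a $(G_S^0,G_T^0)$-system which is finite on both sides. Apply Proposition \ref{full} with $F=\bar B$, $K'=A$ and $K$ a rank two free factor of $\bar A$. The hypothesis on $K$ holds by (A3). By symmetry, we obtain
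\begin{equation}\label{big}
p_{A,B}\le p(A,B)\quad\text{and}\quad p_{A,B}\le p(\bar A,\bar B).
\end{equation}

(2) By (1), $S=S'$ if and only if $T=T'$. Suppose that $S,S'$ are distinct and compatible, and choose $B$ with $p_{A,B}p_{S',T'}\ne0$. We have $p_{S',T'}\le p(G_{S'},G_{T'})$. By \eqref{big} and Lemma \ref{loc}(3), both $p(A\cap G_{S'},B\cap G_{T'})$ and $p(\bar A\cap G_{S'},\bar B\cap G_{T'})$ are nonzero. Lemma \ref{comp}(1) and \eqref{size} show that $T,T'$ are compatible. The converse is the mirror statement.

(3) We may assume that $T\ne T'$. Put $x=p_{S,T}p_{S',T'}$ and $L=G_T\cap G_{T'}$. By \eqref{trace} and (1), $\Tr_L(x^*x)\le\Tr_G(1)<\infty$. So $S''\mapsto\Tr_L(xp_{S'',T}x^*)$ is a finite measure on $\sS$, invariant under $G_S\cap G_{S'}$. By Lemma \ref{comp}(2), it is supported on $\{S,S'\}$. Since $xp_{S',T}=0$, we get $x=xp_{S,T}$. Hence $x$ is self-adjoint.
\end{proof}

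\section{Superrigidity results}\label{S7}

We begin with a uniqueness statement. It relies on the fact that $G$ is icc \cite{BH04}.

\begin{lem}\label{uniq}
Let a group $\Gamma$ act on a semifinite algebra, preserving a trace $\Tr$, and let $\delta:\Gamma\to G$ be a homomorphism with finite index image. Let $(E(x))_{x\in G}$ be a partition of unity with $\gamma\cdot E(x)=E(\delta(\gamma)x\delta(\gamma)^{-1})$. Then every $\Gamma$-invariant element $y$ with $\Tr(y^*y)<\infty$ satisfies $y=yE(1)$.
\end{lem}

\begin{proof}
The finite measure $x\mapsto\Tr(yE(x)y^*)$ is invariant under conjugation by $\delta(\Gamma)$, so it is supported at $1$.
\end{proof}

Call $\mathbf S=(S_1,\dots,S_N)\in\sS^N$ a \emph{basis} if the $S_i$ are the edges of a rose with trivial vertex group. The group $G$ acts transitively on bases. The stabilizer of a basis is the group $\{\pm1\}^N$ of inversions of the petals.

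We recall the description of the refinements of such a rose \cite{CV86}. Denote its half-edges by $i^\pm$. The splittings $S\in\sS\setminus\{S_1,\dots,S_N\}$ compatible with all $S_i$ correspond to the partitions of the half-edges into two sides, each of size at least two, for which
\[c(S)=\{i:i^+\text{ and }i^-\text{ lie on different sides}\}\]
is nonempty. Replacing $S_i$ by $S$ gives a basis if and only if $i\in c(S)$. Two such splittings are compatible if and only if a side of one is disjoint from a side of the other.

For $i\ne j$, let $S(i^\epsilon,j^\eta)$ be the splitting with side $\{i^\epsilon,j^\eta\}$. We call it a \emph{pair splitting}. Let $\sS(\mathbf S)$ be the set consisting of the $S_i$ and the pair splittings.

\begin{proof}[Proof of Theorem \ref{B}]
We use the notation of Section \ref{S6}.

\begin{claim}\label{basis}
If $\bigwedge_{i=1}^Np_{S_i,T_i}\ne0$, then $(S_i)$ is a basis if and only if $(T_i)$ is.
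\end{claim}

\noindent\emph{Proof of Claim \ref{basis}.}
Suppose that $(T_i)$ is a basis. By Theorem \ref{matrix}, the $S_i$ are distinct and pairwise compatible, so they are the edges of a free splitting. By Lemma \ref{loc}(3), $p(\bigcap G_{S_i},\bigcap G_{T_i})\ne0$. So $\bigcap G_{S_i}$ is finite, by \eqref{size}. A nontrivial vertex group would give twists of infinite order in this intersection. Hence the vertex groups are trivial, and the quotient graph has rank $N$ and $N$ edges. It is a rose. The converse is the mirror statement. \hfill$\blacksquare$

\begin{claim}\label{local}
For every basis $\mathbf S$, the projections $E_{\mathbf S}(g)=\bigwedge_{S\in\sS(\mathbf S)}p_{S,gS}$, $g\in G$, form a partition of unity.
\end{claim}

\noindent\emph{Proof of Claim \ref{local}.}
They are pairwise orthogonal, because $\sS(\mathbf S)$ has trivial pointwise stabilizer. By Theorem \ref{matrix}(3) and Claim \ref{basis}, the products $\prod_ip_{S_i,T_i}$, over all bases $(T_i)$, form a partition of unity. By equivariance, it suffices to show that $z=\prod_ip_{S_i,S_i}$ is covered by the $E_{\mathbf S}(g)$ with $g\in\{\pm1\}^N$.

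Let $S$ be a splitting as above with $|c(S)|\ge2$. Each pair $S,S_i$ lies in a basis, so $p_{S,T}$ commutes with $z$. The projections $z_{S,T}=zp_{S,T}$, $T\in\sS$, thus add up to $z$. If $z_{S,T}\ne0$, then $T$ is compatible with and distinct from all $S_i$, and $c(T)=c(S)$ by Claim \ref{basis}.

If moreover $S$ is a pair splitting, then so is $T$. For $N=3$, every splitting with $|c(T)|=2$ is a pair splitting. For $N\ge4$, write $c(S)=\{i,j\}$, and let $S'$ have side $\{l^+:l\ne i,j\}$, so that $S'$ is compatible with $S$. Choose $T'$ with $z_{S,T}z_{S',T'}\ne0$. Then $T'$ is compatible with $T$ and separates $l^+$ from $l^-$ for all $l\ne i,j$. So the two sides of $T$ cannot both contain a set $\{l^+,l^-\}$, and $T$ is a pair splitting.

For $S=S(i^\epsilon,j^\eta)$, define self-adjoint unitaries in $z\N z$ by
\[s_i(S)=\sum_{\epsilon',\eta'}\epsilon\epsilon'\,z_{S,S(i^{\epsilon'},j^{\eta'})},\qquad s_j(S)=\sum_{\epsilon',\eta'}\eta\eta'\,z_{S,S(i^{\epsilon'},j^{\eta'})}.\]
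They commute. For distinct $i,j,l$, the splittings $S(i^\epsilon,j^\eta)$ and $S(i^{\epsilon'},l^{\eta'})$ are compatible exactly when $\epsilon\ne\epsilon'$. Theorem \ref{matrix}(2) therefore gives $s_i(S)s_i(S')=z$ whenever $S,S'$ are pair splittings with $c(S)\cap c(S')=\{i\}$. As $N\ge3$, it follows that $s_i=s_i(S)$ does not depend on $S$. The unitaries $s_1,\dots,s_N$ commute pairwise. Their joint spectral projection at $g\in\{\pm1\}^N$ lies under $E_{\mathbf S}(g)$. \hfill$\blacksquare$

\smallskip
Let $\mathbf S'$ be obtained from $\mathbf S$ by the Nielsen move which replaces $S_1$ with $S(1^+,2^+)$. The set $\sS(\mathbf S)\cap\sS(\mathbf S')$ contains all the $S_i$, as well as $S(1^+,2^+)$ and $S(2^-,l^+)$ for $l\ge3$. Its pointwise stabilizer is therefore trivial. Hence $E_{\mathbf S}(g)E_{\mathbf S'}(g')=0$ for $g\ne g'$, and $E_{\mathbf S}=E_{\mathbf S'}$. Any two bases are connected by such moves and by reorderings, so $E_{\mathbf S}$ does not depend on $\mathbf S$. Since $(g,h)\cdot E_{\mathbf S}(x)=E_{g\mathbf S}(hxg^{-1})$, the projections $E(x)=E_{\mathbf S}(x^{-1})$ have the required equivariance.

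The projection $E(1)$ is a fundamental domain, so it has finite trace. Let $y$ be its conditional expectation onto $\M$. Lemma \ref{uniq}, for the diagonal subgroup of $G\times G$, gives $y\le E(1)$. The traces agree, so $E(1)=y\in\M$. The same lemma gives uniqueness.
\end{proof}

We now pass to an arbitrary group $\Lambda$. The last step of the proof is Furman's argument \cite{Fu99}, see also \cite{Ki06}. To reach it, we must produce an invariant abelian subalgebra of the coupling. When the coupling comes from an equality $\L(G)=\L(\Lambda)$, the algebra $\M_2$ below is the basic construction for the comultiplication of \cite{IPV10}.

\begin{proof}[Proof of Theorem \ref{A}]
Let $e_G,e_\Lambda\in\M$ be fundamental domains. Let $\M_n$ be the fixed point algebra of the diagonal action of $\Lambda$ on $\M^{\oo n}$, with the trace $\Tr_\Lambda$ and the action of $G^n$. Then $\M_2$ is a coupling of $G$ with itself \cite{IPR19}. Indeed, $\sum_\lambda\lambda\cdot(e_G\otimes e_\Lambda)$ is a fundamental domain for the first copy of $G$, of trace $\Tr(e_G)\Tr(e_\Lambda)$, and similarly for the second. Let $(D(x))_{x\in G}$ be the partition given by Theorem \ref{B}. By uniqueness, the flip sends $D(x)$ to $D(x^{-1})$. We use leg notation for its copies in $\M_3$.

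\begin{claim}\label{cocycle}
For all $x,x'\in G$, the projections $D_{12}(x)$ and $D_{13}(x')$ commute, and their product lies under $D_{23}(x^{-1}x')$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cocycle}.}
By equivariance, we may take $x=x'=1$. The element $d=(\mathrm{id}\otimes\Tr)(D(1))$ of the extended positive cone of $\M$ is $G\times\Lambda$-invariant, and $\Tr_\Lambda(d)=\Tr_\Lambda(D(1))<\infty$. So the invariant projections $c_n=1_{[0,n]}(d)$ increase to $1$. The element
\[y_n=D_{12}(1)(c_n\otimes1\otimes1)D_{13}(1)\]
is invariant under the diagonal copy of $G$. Use the fundamental domain $e_\Lambda\otimes1\otimes1$ and apply $\Tr$ to the second leg first. This gives
\[\Tr_\Lambda(y_n^*y_n)=\Tr_\Lambda\big(D(1)(c_nd\otimes1)D(1)\big)\le n\Tr_\Lambda(D(1))<\infty.\]
By Lemma \ref{uniq}, $y_n=y_nD_{12}(1)=y_nD_{23}(1)$. Now let $n\to\infty$. \hfill$\blacksquare$

\smallskip
Let $\A\subset\M$ be generated by the slices $(\mathrm{id}\otimes\psi)(D(x))$, for $\psi\in\M_*$ and $x\in G$. This algebra is $G\times\Lambda$-invariant, and it is abelian by the claim. We have $D(x)\in\A\oo\M$, and the flip symmetry gives $D(x)\in\A\oo\A$.

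Write $\A=L^\infty(\Omega)$, with a nonsingular action of $G\times\Lambda$ on $\Omega$. The partition $D$ is given by a measurable map $\Phi:\Omega^2\to G$ which satisfies, almost everywhere,
\[\Phi(g\lambda y,h\lambda z)=g\Phi(y,z)h^{-1},\qquad\Phi(y,z)=\Phi(x,y)^{-1}\Phi(x,z).\]
By Fubini's theorem, for a suitable $x_0$ the map $\varphi(y)=\Phi(x_0,y)^{-1}$ satisfies $\varphi(gy)=g\varphi(y)$ and $\Phi(y,z)=\varphi(y)\varphi(z)^{-1}$. As $\Phi$ is $\Lambda$-invariant, $\varphi(\lambda y)^{-1}\varphi(y)$ is almost everywhere equal to a constant $\delta(\lambda)$. Then $\delta$ is a homomorphism, and $E(x)=1_{\{\varphi=x\}}$ has the stated equivariance.

The projection $E(1)$ is a fundamental domain for $G$, so its trace is finite and nonzero. It is fixed by $\ker\delta$, which has a fundamental domain. So $\ker\delta$ is finite. Finally, let $f$ be the sum of the $E(x)$ over a transversal for $G/\delta(\Lambda)$. Then $\sum_\lambda\lambda\cdot f=|\ker\delta|$, and hence
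\[[G:\delta(\Lambda)]\Tr(E(1))=\Tr(f)=|\ker\delta|\Tr(e_\Lambda)<\infty.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\Lambda$ be an icc group and $\K$ a nonzero $\L(\Gamma)$-$\L(\Lambda)$-bimodule of finite left and right dimensions. Let $\R$ be the hyperfinite II$_1$ factor. As in \cite{IPR19}, $\M=\mathbb B(\K)\oo\R$ is a coupling of $\Gamma$ and $\Lambda$. Indeed, if $d$ is the left dimension, comparing modules over $\L(\Gamma)\oo\R^{\rm op}$ shows that $\M$ is $\Gamma$-equivariantly isomorphic to $\mathbb B(\ell^2\Gamma)\oo\R^d$, and similarly for $\Lambda$.

Inducing from $\Gamma$ to $G$ gives a coupling of $G$ and $\Lambda$ which has $\M$ as a direct summand. Theorem \ref{A} provides a homomorphism $\delta:\Lambda\to G$, injective since $\Lambda$ is icc. It also provides a $\Gamma\times\Lambda$-equivariant partition of unity $(E(x))_{x\in G}$ in $\M$, by projections of finite trace.

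Fix $x$. Apply Lemma \ref{uniq} to the partition $(E(x'x))_{x'\in G}$ and to the group of pairs $(\gamma,\lambda)$ with $\gamma x=x\delta(\lambda)$. It gives $wE(x)w^*\le E(x)$ for every unitary $w\in1\otimes\R$. So $E(x)$ is a finite rank projection in $\mathbb B(\K)$. The left and right dimensions of $\K$ are therefore the integers
\[\sum_{x\in\Gamma\backslash G}\operatorname{rank}E(x)\qquad\text{and}\qquad\sum_{x\in G/\delta(\Lambda)}\operatorname{rank}E(x).\]
Taking for $\K$ the $L^2$-space of the basic construction of a finite index subfactor proves (2).

In (1), $\Lambda$ is icc, and $\theta$ defines a bimodule whose two dimensions are $t$ and $1/t$. So $t=1$, and $\K=L^2(\L(\Lambda))$ with the left action given by $\theta$. The nonzero $E(x)$ have rank one and are indexed by a single coset $\Gamma x=x\delta(\Lambda)$. The equation $\gamma x=x\delta(\rho(\gamma))$ defines an isomorphism $\rho:\Gamma\to\Lambda$. A unit vector $w\in E(x)\K$ satisfies $\theta(u_\gamma)w=\eta(\gamma)wv_{\rho(\gamma)}$ for a character $\eta$. Then $ww^*$ commutes with $\L(\Lambda)$, so $w$ is a unitary.
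\end{proof}

\end{document}
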